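\documentclass[12pt,a4paper,centertags]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\begin{document}
\title[The sharp strong Feller threshold]{Analyticity and the sharp strong Feller threshold for a 3D stochastic Navier-Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the 3D Navier-Stokes equation with the non degenerate additive noise studied by Flandoli and Romito. In total variation, every Markov transition kernel is real analytic in the initial condition on $D(A)$ and smooth on the critical space $H^{1/2}$. The exponent $\frac12$ is sharp: at short times no kernel is Feller on $H^s$, $0\le s<\frac12$. The counterexample also gives non uniqueness in law for energy solutions, with no deterministic force.
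\end{abstract}
\maketitle

\section{Introduction}
It has long been hoped that a non degenerate noise makes the 3D Navier-Stokes equations well posed. The main evidence is that Markov families of weak solutions depend continuously on the initial condition. We study how regular this dependence is, and we find the Sobolev exponent at which it is lost.

On the torus $\mathcal T=(\R/2\pi\mathbb Z)^3$ we consider
\begin{equation}\label{e:NS}
\partial_tu+(u\cdot\nabla)u+\nabla p=\Delta u+\sum_i\sigma_ih_i\dot\beta_i,\qquad\Div u=0,
\end{equation}
where $(h_i,\lambda_i)$ are the eigenpairs of the Stokes operator $A$, the $\beta_i$ are independent Brownian motions and $\sigma_i^2=\lambda_i^{-3}$. We write $P_t(x)$ for the transition probability $P(t,x,\cdot)$ of a Markov kernel and $\|\cdot\|_s$ for the $H^s$ norm.

Strong Feller kernels in $D(A)=H^2$ were constructed by Da Prato \& Debussche \cite{DD}, Debussche \& Odasso \cite{DO} and Flandoli \& Romito \cite{FR08}. The main theorem of Flandoli \& Romito \cite{FR07} states that, for every kernel, $t\le T$ and small $h$,
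\[
\|P_t(x+h)-P_t(x)\|_\TV\le\frac{C_T}{t\wedge1}(1+\|x\|_2^6)\|h\|_2\log(\|h\|_2^{-1}).
\]
Lipschitz bounds, with weight $1+\|x\|_2^2$, are obtained by a heavier method in \cite{DD} and in Flandoli \cite{F}. The widest range of topologies known to us is due to Romito \cite{Rom}, who proves the strong Feller property in $H^s$ for all $s>\frac12$. He leaves the endpoint open, and the optimality of $\frac12$ is there suggested by scaling. We know of no result on higher derivatives.

We prove three results, valid for every Markov kernel. First, $P_t$ is \emph{real analytic} on $D(A)$, with a radius that depends neither on $x$ nor on $t$ (Theorem \ref{t:analytic}). The bound on the first derivative gives, for all $x,h\in D(A)$,
\begin{equation}\label{e:lip}
\|P_t(x+h)-P_t(x)\|_\TV\le C\bigl(t^{-1}+1+\|x\|_2^2\bigr)\|h\|_2,
\end{equation}
and the rate $t^{-1}$ is optimal. Second, $P_t$ is $C^\infty$ on $H^{1/2}$, and at each point of $H^{1/2}$ it is continuous even for the $L^2$ topology (Theorem \ref{t:critical}). Third, there is a datum lying in every $H^s$, $s<\frac12$, at which $P_t$ is discontinuous in all these topologies for all small $t$ (Theorem \ref{t:counter}). Thus, for $s\ge0$,
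\[
(P_t)_{t>0}\text{ is strong Feller in }H^s\quad\Longleftrightarrow\quad s\ge\tfrac12.
\]

The positive results keep the short time comparison of \cite{FR07}. We combine it with a complexified coupling by change of measure (for the real version see \cite{ATW}), and with a balance between approximation and regularity in the spirit of \cite{DR,BC}.

The counterexample follows the instability programme of Jia \& \v Sver\'ak \cite{JS}, Vishik \cite{Vis} and Albritton, Bru\'e \& Colombo \cite{ABC}. Non uniqueness of unforced deterministic Leray solutions was recently obtained with computer assistance by Hou, Wang \& Yang \cite{HWY} (see also \cite{CIJP}), and analytically by Hou, Qin, Song \& Zhang \cite{HQSZ}. The latter work is the closest to ours. Our background flow, a geometric array of elongated Gaussian swirls corrected to an exact solution, is of the type introduced there. The mechanism in \cite{HQSZ} is an axisymmetric instability with quadratic transfer between scales. We use instead a linear transfer in the second angular mode.

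Deterministic non uniqueness does not suffice for our purpose, since a strong instability may amplify the noise and erase the memory of the initial perturbation. We need a flow that is unstable, but only weakly so, with respect to \emph{all} perturbations. We construct it from scratch. With noise, non uniqueness in law was previously known for solutions outside the energy class \cite{HZZ}, or in the presence of a specially chosen force \cite{BJLZ,HZZ2}.

\section{Preliminaries}
\subsection{Notations}
Let $H$ be the space of divergence free, zero mean fields in $L^2(\mathcal T)$, and $H^s=D(A^{s/2})$ with $\|x\|_s=\|A^{s/2}x\|_{L^2}$. Let $\Pi$ be the Leray projector and set
\[
\N=\Pi\Div,\quad B(u,v)=\N(u\otimes v),\quad u\odot v=u\otimes v+v\otimes u,\quad G_t=e^{t\Delta},
\]
\[
\B(u,v)(t)=-\int_0^tG_{t-s}B(u(s),v(s))\,ds.
\]
We use the standard product estimates
\begin{equation}\label{e:prod}
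\begin{gathered}
\|B(u,v)\|_1\le C\|u\|_2\|v\|_2,\qquad\|B(u,v)\|_{-1/2}\le C\|u\|_1\|v\|_1,\\
\|B(u,v)\|_{1/2}\le C(\|u\|_1\|v\|_2+\|u\|_2\|v\|_1).
\end{gathered}
\end{equation}
We denote by $\mathcal M$ the Banach space of complex Borel measures on $H$ with the total variation norm.

\subsection{Definitions, assumptions and known results}
Let $W$ be a cylindrical Wiener process on $H$ and $z(t)=\int_0^tG_{t-s}A^{-3/2}dW_s$. The mild form of \eqref{e:NS} is
\begin{equation}\label{e:mild}
u=Gx+\B(u,u)+z.
\end{equation}
The process $z$ is continuous in $D(A)$ and, by \cite[Appendix A.1]{FR07},
\begin{equation}\label{e:tail}
\mathbb P\Bigl[\sup_{s\le\eps}\|z(s)\|_2\ge K\Bigr]\le Ce^{-cK^2/\eps},\qquad K\ge\tfrac12,\quad\eps\le2.
\end{equation}

A solution $\mathbb P_x$ of the martingale problem for \eqref{e:NS} determines $W$ and $z$ as functions of the canonical process $\xi$. Following \cite[Definition 2.2]{Rom}, we call it an \emph{energy martingale solution} if $v=\xi-z$ lies almost surely in $L^\infty_{loc}H\cap L^2_{loc}H^1$ and, for $s=0$ and almost every $s>0$, and for all $t\ge s$,
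\[
\|v(t)\|_0^2+2\int_s^t\|v\|_1^2\le\|v(s)\|_0^2+2\int_s^t\langle B(v+z,v),z\rangle\quad\text{a.s.}
\]

\begin{definition}
A \emph{Markov kernel} is a jointly measurable family $P_t(x)$, $x\in H$, of time marginals of energy martingale solutions such that, for every $x$, almost every $s$ and all $t\ge s$,
\begin{equation}\label{e:CK}
P_t(x)=\mathbb E^{\mathbb P_x}[P_{t-s}(\xi_s)].
\end{equation}
\end{definition}

Such kernels exist \cite[Theorem 2.3]{Rom}. For a kernel defined only on $D(A)$, as in \cite{FR07}, the proofs below apply with initial conditions restricted to $D(A)$. An energy inequality is implicit in \cite{FR07}, through the weak-strong uniqueness quoted there from \cite{FR08}. We use it only in the following classical estimate (see \cite{Ser} and \cite[Section 3.2]{Rom}).

\begin{lemma}\label{l:ws}
Let $\mathbb P_y$ be an energy martingale solution. Almost surely, every solution $u\in L^4(0,T;L^6)$ of \eqref{e:mild}, with any $x\in H$, satisfies
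\[
\sup_{[0,T]}\|\xi-u\|_0^2+\int_0^T\|\xi-u\|_1^2\le C\|y-x\|_0^2\exp\Bigl(C\int_0^T\|u\|_{L^6}^4\Bigr).
\]
\end{lemma}
\begin{proof}
Since $u\otimes u\in L^2L^2$, the field $u-z$ lies in the energy class and satisfies the energy equality. Serrin's computation gives, for $w=\xi-u$,
\[
\|w(t)\|_0^2+2\int_0^t\|w\|_1^2\le\|y-x\|_0^2+2\int_0^t|\langle B(w,w),u\rangle|.
\]
The last integrand is at most $C\|u\|_{L^6}\|w\|_0^{1/2}\|w\|_1^{3/2}$. Apply Young's and Gronwall's inequalities.
\end{proof}

\section{Analyticity and critical regularity}
\begin{theorem}\label{t:analytic}
There are $\rho,C>0$ such that, for every Markov kernel and $t>0$, the map $P_t:D(A)\to\mathcal M$ extends holomorphically to the strip $\{x+ih:\|h\|_2<\rho\}$. With $\tau=t\wedge(1+\|x\|_2)^{-2}$ and $n\ge1$,
\[
\|P_t(x+ih)\|_\TV\le Ce^{C\tau^{-2}\|h\|_2^2},\qquad\|D^nP_t(x)\|\le C^nn!\,\tau^{-n},
\]
and \eqref{e:lip} holds.
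\end{theorem}

\begin{theorem}\label{t:critical}
For every Markov kernel and $t>0$, the map $P_t:H^{1/2}\to\mathcal M$ is $C^\infty$. Moreover, if $x\in H^{1/2}$ and $y\to x$ in $H$, then $P_t(y)\to P_t(x)$ in $\mathcal M$.
\end{theorem}

Both theorems follow from one approximation result, which is proved in the next subsection. We treat two cases together. In each we fix a space $\E$ of data, two exponents, and a norm on paths over $[0,2\eps]$, $\eps\le1$:
\begin{align*}
&\E=D(A),\ \kappa=1,\ \beta=2:&\tn u_\eps&=\eps^{1/2}\sup_s\|u\|_2;\\
&\E=H^{1/2},\ \kappa=2,\ \beta=\tfrac32:&\tn u_\eps&=\|u\|_{L^4H^1}+\sup_s\bigl(s^{1/4}\|u\|_1+s^{3/4}\|u\|_2\bigr).
\end{align*}
In both cases $\tn{Gx}_\eps\le C\|x\|_\E$, and $\tn{Gx}_\eps$ decreases to $0$ as $\eps\downarrow0$.

\begin{proposition}\label{p:approx}
There are $\delta,r_0,c,C>0$ with the following property. If $\eps\le1\wedge\frac t2$ and $\tn{Gx}_\eps\le\delta$, there is a holomorphic map $F_\eps$ from the complex ball $\{\|h\|_\E<r_0\}$ to $\mathcal M$ such that
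\[
\|F_\eps(h)\|_\TV\le\exp\bigl(C\eps^{-2\kappa}\|\mathrm{Im}\,h\|_\E^2\bigr)
\]
and, for real $h$, $\|F_\eps(h)-P_t(x+h)\|_\TV\le Ce^{-c\eps^{-\beta}}$.
\end{proposition}

We also need the two constants theorem, in this form. Suppose a holomorphic map on a ball of radius $3\rho$ with real centre is bounded by $M$, and by $m\le M$ at real points. Then it is bounded by $m^\theta M^{1-\theta}$ on the concentric ball of radius $\rho$, for a universal $\theta>0$. To see this at $h_1+ih_2$, restrict the map to $h_1+\zeta h_2$, $|\zeta|<2$.

\begin{proof}[Proof of Theorem \ref{t:analytic}]
Take $\E=D(A)$, $\eps_j=c_02^{-j}\tau$ with $c_0$ small, and $D_j=F_{\eps_{j+1}}-F_{\eps_j}$. On the ball of radius $3\rho\le r_0$, the map $D_j$ is bounded by $2\exp(C\rho^2\eps_j^{-2})$, and at real points by $Ce^{-c\eps_j^{-2}}$. The two powers of $\eps_j$ coincide. Hence, for a small universal $\rho$, the two constants theorem gives $\|D_j\|_\TV\le Ce^{-c'\eps_j^{-2}}$ on the ball of radius $\rho$.

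The series $F_{\eps_0}+\sum_jD_j$ therefore extends $P_t(x+\cdot)$ to this ball, with bound $C\exp(C\tau^{-2}\|\mathrm{Im}\,h\|_2^2)$. Extensions from different centres agree by the identity theorem. Cauchy's estimates on the ball of radius $\rho\tau$ bound the derivatives, and give \eqref{e:lip} for $\|h\|_2\le\rho\tau/2$. For larger $h$, \eqref{e:lip} is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:critical}]
Take $\E=H^{1/2}$, any admissible $\eps$, and $\eps_j=2^{-j}\eps$. Let $h$ be real with $\|h\|_{1/2}\le r_0/2$. On the complex ball of centre $h$ and radius $r_0\eps_j^2/2$, the map $D_j$ is bounded by $C$. The two constants theorem and Cauchy's estimates give
\[
\|D^nD_j(h)\|\le C_n\eps_j^{-2n}\exp(-c\eps_j^{-3/2}),
\]
which is summable for each $n$. So $P_t$ is $C^\infty$, and as before
\begin{equation}\label{e:critlip}
\|P_t(x+h)-P_t(x)\|_\TV\le C\eps^{-2}\|h\|_{1/2},\qquad h\in H^{1/2}.
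\end{equation}

Now let $y\in H$ and $\eps\le t/4$. By \eqref{e:bil} below, outside an event of probability $Ce^{-c\eps^{-3/2}}$ equation \eqref{e:mild} has a solution $u$ with $\tn u_\eps\le C$. For $s\in[\eps,2\eps]$ we have $\|u(s)\|_2\le C\eps^{-3/4}$, so \eqref{e:critlip} holds at the point $u(s)$ and time $t-s$, with a constant $C_\eps$. Average \eqref{e:CK} over $s\in[\eps,2\eps]$ for both $x$ and $y$. By Lemma \ref{l:ws}, $\xi=u$ under $\mathbb P_x$, and $\int_0^{2\eps}\|\xi-u\|_1^2\le C\|y-x\|_0^2$ under $\mathbb P_y$. Hence
\[
\|P_t(y)-P_t(x)\|_\TV\le C_\eps\|y-x\|_0+Ce^{-c\eps^{-3/2}}.
\]
Let $y\to x$ and then $\eps\to0$.
\end{proof}

\subsection{Holomorphic approximation}
\begin{proof}[Proof of Proposition \ref{p:approx}]
By \eqref{e:prod}, heat smoothing and \eqref{e:tail}, uniformly in $\eps$,
\begin{equation}\label{e:bil}
\tn{\B(u,v)}_\eps\le C\tn u_\eps\tn v_\eps,\qquad\mathbb P[\tn z_\eps\ge\delta/2]\le C_\delta e^{-c_\delta\eps^{-\beta}}.
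\end{equation}
For the term $s^{3/4}\|\cdot\|_2$, use the $H^{-1/2}$ bound on $[0,s/2]$ and the $H^{1/2}$ bound on $[s/2,s]$.

Let $\hat z$ equal $z$ until the first $s$ with $\tn{z\mathbf 1_{[0,s]}}_\eps=\delta$, and $0$ afterwards. Let $\chi$ equal $1$ on $[0,\eps/2]$ and $0$ on $[\eps,2\eps]$, and be linear in between. If $\delta$ and $r_0$ are small and $\|h\|_\E<2r_0$, Picard iteration gives small adapted solutions of
\[
u=Gx+\B(u,u)+\hat z,\qquad v=Gh+\B(u,v)+\B(v,u)+\B(\chi v,v).
\]
Here $v$ is holomorphic in $h$ and $\tn v_\eps\le C\|h\|_\E$. The $H^2$ energy estimate gives
\[
\int_{\eps/2}^\eps\|v\|_3^2\le C\Bigl(1+\eps\sup_{[\eps/2,\eps]}(\|u\|_2+\|v\|_2)^2\Bigr)\sup_{[\eps/2,\eps]}\|v\|_2^2.
\]
Hence $g=\chi'A^{3/2}v$ satisfies $\|g\|_{L^2H}\le C\eps^{-\kappa}\|h\|_\E$ for every sample. As $g$ is real for real $h$, Cauchy's estimate gives $\|\mathrm{Im}\,g\|_{L^2H}\le C\eps^{-\kappa}\|\mathrm{Im}\,h\|_\E$ for $\|h\|_\E<r_0$.

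Extend the inner product bilinearly and set
\[
\mathcal D(g)=\exp\Bigl(-\int\langle g,dW\rangle-\frac12\int\langle g,g\rangle\Bigr),\qquad\Phi(u)=\frac1\eps\int_\eps^{2\eps}P_{t-s}(u(s))\,ds,
\]
and $F_\eps(h)=\mathbb E[\mathcal D(g)\Phi(u)]$. The density $\mathcal D(g)$ is holomorphic in $h$ and bounded in $L^2(\mathbb P)$, so $F_\eps$ is holomorphic. The identity $|\mathcal D(g)|=\mathcal D(\mathrm{Re}\,g)\exp(\frac12\|\mathrm{Im}\,g\|_{L^2H}^2)$ gives the first bound.

Let $h$ be real. By Girsanov's theorem, under $\mathcal D(g)\mathbb P$ the process $\tilde z(s)=z(s)+\int_0^sG_{s-r}\chi'v\,dr$ has the law of $z$. For $r_0$ small, $\tn{\tilde z-z}_\eps\le\delta/2$. So on the event $\{\tn{\tilde z}_\eps<\delta/2\}$ we have $\hat z=z$. There $u+\chi v$ solves \eqref{e:mild} with datum $x+h$ and noise $\tilde z$, and it equals $u$ on $[\eps,2\eps]$.

On the other hand, $P_t(x+h)=\mathbb E^{\mathbb P_{x+h}}[\Phi(\xi)]$ by \eqref{e:CK}. By Lemma \ref{l:ws}, on $\{\tn z_\eps<\delta/2\}$ the path $\xi$ is the same function of $z$ as $u+\chi v$ is of $\tilde z$. The second bound follows from \eqref{e:bil}.
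\end{proof}

\subsection{Optimality of the rate in time}
Let $t=\lambda_i^{-1}\to0$, and start from $x=0$ or $x=t^2h_i$. These data are at distance $t$ in $D(A)$. By the H\"older continuity of $z$ and by \eqref{e:prod}, in probability $\sup_{[0,t]}\|\xi\|_2=O(t^{1/5})$ and $\sup_{[0,t]}\|\xi\|_{7/4}=O(t^{1/3})$. Therefore
\[
|\langle\B(\xi,\xi)(t),h_i\rangle|\le Ct^{3/2}\sup\|\xi\|_2\|\xi\|_{7/4}=o(t^2).
\]
So $t^{-2}\langle\xi_t,h_i\rangle$ converges in law to a Gaussian variable, with mean $0$ in one case and $e^{-1}$ in the other. The total variation distance stays away from $0$, and $t^{-1}$ in \eqref{e:lip} cannot be improved. In particular, the rate $t^{-1+\eps}$ mentioned in \cite{FR07} is not attainable in total variation for this noise.

\section{Loss of continuity below the critical space}
\begin{theorem}\label{t:counter}
There are $x_*\in\bigcap_{s<1/2}H^s$ and smooth $y_n^\pm$, converging to $x_*$ in every $H^s$ with $s<\frac12$, with the following property. For each small $t$ there are closed $L^2$ balls $\Gamma_t^\pm$, at positive distance from each other, such that for any energy martingale solutions
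\[
\lim_{t\to0}\liminf_{n\to\infty}\mathbb P_{y_n^\pm}[\xi_t\in\Gamma_t^\pm]=1.
\]
Hence, for small $t$, no Markov kernel is Feller on $H^s$, $0\le s<\frac12$.
\end{theorem}

The probabilistic part of the proof is short. It rests on the next deterministic statement, whose proof takes up the three subsections below and the appendix.

\begin{proposition}\label{p:pair}
There are $T,C>0$, $x_*\in\bigcap_{s<1/2}H^s$ and continuous curves $c^\pm:(0,T]\to L^2$ with $\|c^+(t)-c^-(t)\|_{L^2}\ge t^{1/3}/C$, such that the following holds. For every measurable $z:(0,T]\to H$ with $\|z(t)\|_{L^\infty}\le1$, equation \eqref{e:mild} with datum $x_*$ has two solutions $u^\pm[z]$. They depend on $z$ in a non anticipating way, and
\[
\|u^\pm\|_{L^\infty}\le Ct^{-1/2},\quad\|u^\pm\|_{L^4}^2\le Ct^{-1/4},\quad\|u^\pm-z-c^\pm\|_{L^2}\le Ct^{5/12}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:counter}]
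Let $s_n\downarrow0$ and $y_n^\pm=u^\pm[0](s_n)$. These fields are smooth by parabolic regularity. For $0\le s<\frac12$,
\[
\|y_n^\pm-G_{s_n}x_*\|_s\le C\int_0^{s_n}(s_n-r)^{-\frac{1+s}2}r^{-\frac14}\,dr\longrightarrow0,
\]
so $y_n^\pm\to x_*$ in $H^s$.

Fix $t<T$. Consider the event on which $\sup_{[0,t]}\|z\|_{L^\infty}\le1$ and $\|z(t)\|_0\le t^{5/12}$. Its probability tends to $1$ as $t\to0$, because $z$ is continuous in $L^\infty$ and $\mathbb E\|z(t)\|_0^2\le Ct$. On this event set $z_n=z(\cdot-s_n)\mathbf 1_{[s_n,s_n+t]}$. Then $u^\pm[z_n](s_n+\cdot)$ is a bounded solution of \eqref{e:mild} on $[0,t]$, with datum $y_n^\pm$ and noise $z$. By Lemma \ref{l:ws} it equals $\xi$.

For large $n$, therefore, $\xi_t$ lies in the ball $\Gamma_t^\pm$ of centre $c^\pm(t)$ and radius $(C+2)t^{5/12}$. As $\frac5{12}>\frac13$, the two balls are at positive distance for small $t$.
\end{proof}

\begin{corollary}
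The martingale problem with initial condition $x_*$ has two energy martingale solutions with different laws.
\end{corollary}
\begin{proof}
Take for $\mathbb P_{y_n^\pm}$ limits of the Galerkin scheme. By the compactness argument that proves existence, they converge along subsequences, in $C([0,\infty);D(A)')$, to energy martingale solutions starting at $x_*$. The sets $\Gamma_t^\pm\cap H$ are closed in $D(A)'$. So for small $t$ the two limits give probability more than $\frac12$ to disjoint events.
\end{proof}

\subsection{The linearised equation}
We work on $\R^3$, or on $\mathcal T$ with $t\le1$. Points are $X=(X_h,X_3)$, with $r=|X_h|$ and $X_h^\perp=(-X_2,X_1,0)$. A field is \emph{axisymmetric} if it is equivariant under rotations about the vertical axis. It is a \emph{swirl} if in addition it is parallel to $X_h^\perp$. Operator norms are taken in $L^2$ unless stated otherwise.

The kernel of $G_t\N$ is bounded by $C(|X|+\sqrt t)^{-4}$, and the symbol of $\N$ is Lipschitz. Let $S_V(t,s)$ be the propagator, on all vector fields, of
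\[
\partial_tw=\Delta w-\N(V\odot w),\qquad|V|\le Kt^{-1/2}.
\]
For $t/s\le L$, iteration of Duhamel's formula shows that $S_V(t,s)$ is bounded on $L^2$ and on $L^\infty$, and maps $L^2$ to $L^\infty$ with norm at most $C(t-s)^{-3/4}$. It is also Lipschitz in $V$ for the norm $\sup\sqrt t|V|$. The constants depend only on $K$ and $L$.

Set $[w]_t=\|w\|_{L^2}+t^{3/4}\|w\|_{L^\infty}$, and let $Y_b$ be the space with norm $\sup_tt^{-b}[w(t)]_t$. Then $Y_a\otimes Y_b\subset Y_{a+b-3/4}$. A \emph{force of order} $b>0$ is a sum of terms of two kinds:
\[
f\text{ or }\Pi f\ \text{ with }\|f\|_{L^2}\le Ct^{b-1},\qquad\Div F\text{ or }\N F\ \text{ with }F\in Y_{b-1/2}.
\]
Its Duhamel integral lies in $Y_b$. For the $L^\infty$ bound on the second kind, use $L^2\to L^\infty$ smoothing on $[0,t/2]$.

The next three lemmas also hold within the class of axisymmetric fields on $\R^3$, when the coefficients are axisymmetric; for Lemma \ref{l:loc} this refers to case (a).

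\begin{lemma}\label{l:inv}
If $\|S_V(t,s)\|\le K(t/s)^\mu$ and $b>\mu\ge0$, then the map $w\mapsto w-\B(V,w)-\B(w,V)$ has an inverse on $Y_b$, bounded in terms of $K,b,\mu$.
\end{lemma}
\begin{proof}
Given $g\in Y_b$, write $w=g+w'$. Then $w'$ must solve the linearised equation with the force $-\N(V\odot g)$, which has order $b$. The part of this force supported in $[2^j,2^{j+1}]$ produces a solution with $[\,\cdot\,]_t\le C2^{jb}$ up to time $2^{j+2}$, hence with $[\,\cdot\,]_t\le C2^{jb}(t/2^j)^\mu$ afterwards. Sum over $2^j\le t$. An element of the kernel satisfies $w(t)=S_V(t,s)w(s)$, and $s\to0$ shows that it vanishes.
\end{proof}

\begin{lemma}\label{l:four}
Let $V$ be independent of $X_3$. If $\|S_V(t,s)\|\le K(t/s)^\mu$ on the space $L^2(\R^2;\mathbb C^3)$ of fields independent of $X_3$, then $\|S_V(t,s)\|\le C(t/s)^\mu$ on $L^2(\R^3)$.
\end{lemma}
\begin{proof}
At vertical frequency $k$, factor out $e^{-k^2(t-s)}$. As the symbol of $\N$ is Lipschitz, what remains is the planar equation perturbed by an operator of norm at most $C|k|t^{-1/2}$. Gronwall's lemma gives the bound $K(t/s)^\mu\exp(C|k|\sqrt{t-s}-k^2(t-s))$.
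\end{proof}

\begin{lemma}\label{l:loc}
Let $V$ and $V^Y$ be bounded by $K$ on $[1,L]\times\R^3$, and let $\ell\ge1$. Assume that $|V-V^Y|\le\delta$ either
\begin{enumerate}
\item[(a)] on $\{|X_3-Y|\le\ell\}$, for each $Y\in\R$, or
\item[(b)] on $\{|X-Y|\le\ell\}$, for each $Y\in\R^3$, with $V$ periodic and $S_V$ acting on periodic fields.
\end{enumerate}
Then $\|S_V(L,1)\|\le\sup_Y\|S_{V^Y}(L,1)\|+C_{K,L}(\delta+\ell^{-1/2})$.
\end{lemma}
\begin{proof}
Let $\phi_Y$ be a smooth bump of width $\ell$ centred at $Y$, in one or three variables, normalised in $L^2$. Then $\|\phi_Yw\|_{L^2_YL^2_X}=\|w\|_{L^2}$, where in case (b) $Y$ runs over a period cell. For a convolution kernel $k$, Minkowski's inequality gives
\[
\|[\phi_Y,k*]F\|_{L^2_YL^2_X}\le C\ell^{-1/2}\|F\|_{L^2}\int|k(X)||X|^{1/2}\,dX.
\]
The integral is at most $Ct^{1/4}$ for $G_t$ and $Ct^{-1/4}$ for $G_t\N$. So if $w$ solves the equation for $V$, then $\phi_Yw$ solves the mild equation for $V^Y$, up to an error of size $C(\delta+\ell^{-1/2})\|w(1)\|_{L^2}$ in $L^2_YL^2_X$. Solving this Volterra equation gives the claim.
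\end{proof}

\subsection{A weakly unstable self-similar solution}\label{ss:dss}
For $\eps\in(0,1)$ and $\Lambda>2$ set
\begin{equation}\label{e:array}
\Omega_k=\frac{\Lambda^{2k}}{(t+\eps\Lambda^{2k})^2}\exp\Bigl(-\frac{r^2}{4(t+\eps\Lambda^{2k})}\Bigr),\qquad\bar v=\sum_{k\in\mathbb Z}\Omega_kX_h^\perp.
\end{equation}
Each term is a Taylor vortex and solves the heat equation. The field $\bar v$ is \emph{self-similar}, by which we mean that $\bar v(t,X)=\Lambda\bar v(\Lambda^2t,\Lambda X)$. The following is proved in the appendix.

\begin{proposition}\label{p:planar}
There are $\eps$ and $\Lambda$ such that, on $L^2(\R^2;\mathbb C^3)$,
\[
\mu:=\lim_{n\to\infty}\frac{\log\|S_{\bar v}(\Lambda^{2n},1)\|}{\log\Lambda^{2n}}>1.
\]
\end{proposition}

Fix these parameters. Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For small $\sigma>0$ set
\[
\bar u=\bar\Omega X_h^\perp,\qquad\bar\Omega=\sum_k\chi(\sigma\Lambda^{-k}X_3)\Omega_k,\qquad\varrho=r+\sigma|X_3|+\sqrt t.
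\]
This is a self-similar, divergence free swirl. On the support of the $k$-th term, $\Omega_k\le C\Lambda^{2k}(\Lambda^{2k}+\varrho^2)^{-2}$. At each point at most one cut-off has non-zero derivatives. Summing,
\begin{equation}\label{e:ubar}
|\partial_3^j\bar\Omega|\le C\sigma^j\varrho^{-2-j},\qquad j=0,1,2.
\end{equation}

\begin{proposition}\label{p:dss}
For $\sigma$ small there are $R\in(0,1)$ and a self-similar solution $U=R\bar u+\Theta$ of the unforced Navier-Stokes equation on $(0,\infty)\times\R^3$, with $\|\Theta\|_{Y_{1/4}}\le C\sigma^{1/2}$, such that:
\begin{enumerate}
\item[(i)] $\|S_U(t,s)\|\le C_\nu(t/s)^\nu$ for every $\nu>\frac13$;
\item[(ii)] the equation linearised at $U$ has a real solution $\eta\in Y_{1/3}$ whose profiles $t^{5/12}\eta(t,\sqrt t\,\cdot)$ stay in a compact subset of $L^2\setminus\{0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\underline{\emph{Step 1: frozen fields}.} Let $\bar v^Y(t,X_h)=\bar u(t,X_h,Y)$, so that $\bar v^0=\bar v$. We claim that, uniformly in $Y$, $\sigma$ and $R\in[0,1]$,
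\begin{equation}\label{e:frozen}
\|S_{\bar v^Y}(t,s)\|\le C(t/s)^{\mu+1/16},\qquad\|S_{R\bar v^Y}(t,s)\|_{\text{axisymmetric}}\le C.
\end{equation}
By Lemma \ref{l:four} it is enough to consider planar perturbations.

Put $t_Y=\sigma^2Y^2$. For $t\le t_Y$ we have $|\bar v^Y|\le Ct_Y^{-1/2}$, so the propagator is bounded there. For $t\ge t_Y$ we have $|\bar v^Y-\bar v|\le Ct_Y^{1/2}/t$. Hence on $[2^jt_Y,2^{j+1}t_Y]$ the propagators of $\bar v^Y$ and $\bar v$ differ by at most $C2^{-j/2}$. The discrete Gronwall lemma gives the first bound.

If $V$ is a planar swirl and $w$ is planar and axisymmetric, then $\N(V\odot w)$ is a swirl, and it vanishes when $w$ is a swirl. So the Duhamel series stops after one step, and its norm is at most $1+C\int_s^t(t-t')^{-1/2}t'^{-1/2}dt'\le C$. This is the second bound.

\noindent\underline{\emph{Step 2: a branch of exact solutions}.} Apply Lemma \ref{l:loc}(a) with $\ell=\sigma^{-1/2}$ and $\delta=C\sigma^{1/2}$. For a large fixed $n$ and all small $\sigma$, the norm of $S_{R\bar u}(\Lambda^{2n},1)$ on axisymmetric fields is at most $\Lambda^{n/4}$. By self-similarity, $\|S_{R\bar u}(t,s)\|\le C(t/s)^{1/8}$ on such fields, uniformly in $\sigma$ and $R$.

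We have $(\partial_t-\Delta)\bar u=-\partial_3^2\bar u$. Also $\bar u\cdot\nabla\bar u=\nabla_hp$ with $p=\int_r^\infty\bar\Omega^2r'dr'$, so $\N(\bar u\otimes\bar u)=-\Pi(\partial_3p\,e_3)$. By \eqref{e:ubar}, $\partial_3^2\bar u$ and $\partial_3p$ are bounded by $C\sigma\varrho^{-3}$, whose $L^2$ norm is $C\sigma^{1/2}t^{-3/4}$. Thus $R\bar u$ solves the equation up to a force of order $\frac14$ and size $C\sigma^{1/2}$.

Lemma \ref{l:inv} and the contraction principle in $Y_{1/4}$ give exact axisymmetric solutions $U_R=R\bar u+\Theta_R$, $0\le R\le1$, with $\|\Theta_R\|_{Y_{1/4}}\le C\sigma^{1/2}$. They are continuous in $R$, self-similar by uniqueness, and $U_0=0$.

\noindent\underline{\emph{Step 3: $U_1$ is unstable}.} For self-similar $V$ let
\[
M_Vw=\Lambda^{3/2}\bigl(S_V(\Lambda^2,1)w\bigr)(\Lambda\,\cdot).
\]
Then $M_V^n$ is $S_V(\Lambda^{2n},1)$ followed by an isometry of $L^2$. We compare $M_{U_1}$ with $M_{\bar v}$ by an argument of the type of Keller \& Liverani \cite{KL}. Let $m_p=(1+|X_3|)^p$, let $\Z$ be the space with norm $\|m_{3/4}w\|_{L^2}$, and set $\rho_1=\Lambda^{2\mu-5/8}$.

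For $0<p<1$ we have $|m_p(X)-m_p(X')|\le|X-X'|^p$. By the kernel bound and Duhamel's formula, $[m_p,S_V(t,s)]$ is bounded on $L^2$ by some $C_n$ when $1\le s\le t\le\Lambda^{2n}$. By \eqref{e:frozen} and Lemma \ref{l:loc}(a), $\|S_V(\Lambda^{2n},1)\|\le C\Lambda^{2n\mu+n/8}$ for $V=\bar v$, and for $V=U_1$ if $\sigma\le\sigma(n)$. The rescaled weight is at most $1+\Lambda^{-3n/4}m_{3/4}$. So for these two fields
\begin{equation}\label{e:LY}
\|M_V^nw\|_\Z\le C\rho_1^n\|w\|_\Z+C_n\|w\|_{L^2},
\end{equation}
with $C$ independent of $n$.

Let $Q_\ell$ be multiplication by the indicator of $\{|X_3|\le\ell\}$. By \eqref{e:LY}, $\|M_V^n(1-Q_\ell)\|_\Z\le2C\rho_1^n$ for $\ell=\ell(n)$ large. The operator $m_{1/8}S_{\bar v}(t,1)Q_\ell$ is bounded on $\Z$, by the commutator bound with $p=\frac78$. This has two consequences.

First, $|U_1-\bar v|\le C\sigma^{1/8}m_{1/8}$ for $t\ge1$. So Duhamel's formula gives $\|(M_{U_1}^n-M_{\bar v}^n)Q_\ell\|_\Z\to0$ as $\sigma\to0$. Therefore
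\begin{equation}\label{e:close}
\|M_{U_1}^n-M_{\bar v}^n\|_\Z\le C\rho_1^n\qquad\text{for }\sigma\le\sigma(n).
\end{equation}
Second, $\bar v/m_{1/8}$ vanishes at infinity, so $(M_{\bar v}^n-M_0^n)Q_\ell$ is compact on $\Z$. Indeed, $G_t\N$ composed with a bounded, compactly supported multiplier is Hilbert-Schmidt on $\Z$. The heat part satisfies $\|M_0^n\|_\Z\le C$. Hence the essential spectral radius of $M_{\bar v}$ on $\Z$ is at most $\rho_1$.

The map $w\mapsto\int w\,dX_3$ is bounded from $\Z$ onto $L^2(\R^2)$ and intertwines $S_{\bar v}$ with the planar propagator. Taking the rescaling into account, the spectral radius of $M_{\bar v}$ on $\Z$ is at least $\Lambda^{2\mu-1/2}>\rho_1$.

We can thus choose $\rho_2\in(\rho_1,\Lambda^{2\mu-1/2})$ such that the circle of radius $\rho_2$ misses the spectrum. Splitting $\Z$ along this circle shows that the resolvent of $M_{\bar v}^n$ is $O(\rho_2^{-n})$ on the circle of radius $\rho_2^n$. Take $n$ large and then $\sigma$ small. By \eqref{e:close}, no operator on the segment from $M_{\bar v}^n$ to $M_{U_1}^n$ has spectrum on that circle. By continuity of the Riesz projection, $M_{U_1}$ has spectral radius greater than $\rho_2$ on $\Z$. Iterating \eqref{e:LY}, with $C\rho_1^n<\rho_2^n$, shows that the same holds on $L^2$. Note that $\rho_2>\Lambda^{11/8}$.

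\noindent\underline{\emph{Step 4: tuning}.} On $L^2$ we have $\|M_0\|\le1$, and $M_{U_R}-M_0$ is compact because $U_R(t)\in L^4$. So the spectrum of $M_{U_R}$ outside the unit disc consists of isolated eigenvalues. As $M_{U_R}$ is norm continuous in $R$, the maximum of $1$ and its spectral radius is continuous in $R$. It equals $1$ at $R=0$ and exceeds $\Lambda^{11/8}$ at $R=1$. Choose $R$ where it equals $\Lambda^{2/3}$, and put $U=U_R$. This gives (i).

Let $M_Uw=\lambda w$ with $|\lambda|=\Lambda^{2/3}$, and with $w$ real if $\lambda$ is real. Extend $\tilde\eta(t)=S_U(t,1)w$ to all $t>0$ by $\tilde\eta(\Lambda^2t,\Lambda X)=\lambda\Lambda^{-3/2}\tilde\eta(t,X)$, and set $\eta=\mathrm{Re}\,\tilde\eta$. If $\lambda\notin\R$, then $\mathrm{Re}\,w$ and $\mathrm{Im}\,w$ are independent, so $\mathrm{Re}(e^{i\theta}\tilde\eta(t))\ne0$ for all $\theta$ and $t$. In both cases (ii) follows.
\end{proof}

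\subsection{Passage to the torus}
\begin{proof}[Proof of Proposition \ref{p:pair}]
Let $t\le1$. Let $\chi_0$ be smooth and radial, equal to $1$ for $|X|\le\frac12$ and to $0$ for $|X|\ge1$. Write $Jf$ for the periodic extension of $\chi_0f$. In Fourier variables, $\N J-J\N$ has a kernel bounded by $C|k-k'||\hat\chi_0(k-k')|$. By Schur's test it is bounded from $L^2(\R^3)$ to $L^2(\mathcal T)$. Likewise $[\N,\vartheta]$ is bounded on $L^2(\R^3)$, where $\vartheta=1-\chi_0(4\,\cdot)$. Note that $U\otimes U\in Y_{-1/4}$.

\noindent\underline{\emph{Step 1: decay of $\Theta$}.} Multiply the equation $(\partial_t-\Delta)\Theta=-\N(U\otimes U)+R\partial_3^2\bar u$ by $\vartheta$. This gives $\vartheta\Theta=\B(\vartheta\Theta,\Theta)+g$, where $g$ is the Duhamel integral of
\[
-\N\bigl(\vartheta(U\otimes U-\Theta\otimes\Theta)\bigr)+[\N,\vartheta](U\otimes U)+R\vartheta\partial_3^2\bar u-[\Delta,\vartheta]\Theta.
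\]
Since $\vartheta\bar u$ is bounded, this force has order $\frac12$. For small $\sigma$, the map $\B(\cdot,\Theta)$ is a contraction on both $Y_{1/4}$ and $Y_{1/2}$. Hence $\vartheta\Theta\in Y_{1/2}$. In particular $|U|\le Ct^{-1/4}$ for $|X|\ge\frac14$, and $(1-\chi_0)U\otimes U\in Y_0$.

\noindent\underline{\emph{Step 2: approximate solutions}.} Set $V=JU$, $c^\pm=V\pm J\eta$ and $x_*=RJ\bar u(0)$. The field $x_*$ is a swirl near each lattice point, so it is divergence free with zero mean, and $V(t)\to x_*$ in $L^2$. Its $k$-th term, $k\le0$, has $H^s$ norm $O(\Lambda^{k(1/2-s)})$, and the terms with $k>0$ have a smooth sum. So $x_*\in H^s$ for all $s<\frac12$. By Proposition \ref{p:dss}(ii), $\|J\eta(t)\|_{L^2}\ge ct^{1/3}$ for small $t$.

The residual $(\partial_t-\Delta)V+\N(V\otimes V)$ equals
\[
(\N J-J\N)(U\otimes U)+\N J\bigl((\chi_0-1)U\otimes U\bigr)-(\Delta J-J\Delta)U.
\]
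These terms have orders $\frac34$, $\frac12$ and $\frac12$. The residual of $J\eta$ in the equation linearised at $V$ has the same form, with $U\odot\eta$ in place of $U\otimes U$ and $\eta$ in the last term. Its terms have orders $\frac56$, $\frac7{12}$ and $\frac56$.

On each ball of radius $\frac18$, either $V$ is a translate of $U$ or $|V|\le Ct^{-1/4}$. Rescale $[t,Lt]$ to $[1,L]$ and apply Lemma \ref{l:loc}(b), with $V^Y$ a translate of $U$ or zero. By Proposition \ref{p:dss}(i), for a large fixed $L$ and all small $t$ we get $\|S_V(Lt,t)\|\le L^{3/8}$. So Lemma \ref{l:inv} applies to $V$, for small times, with $\mu=\frac38$ and $b=\frac5{12}$.

\noindent\underline{\emph{Step 3: exact solutions}.} Put $\zeta=\pm J\eta+z$ and look for $u^\pm=V+\zeta+w$. Equation \eqref{e:mild} becomes
\[
w-\B(V,w)-\B(w,V)=g+\B(\zeta,w)+\B(w,\zeta)+\B(w,w).
\]
Here $g$ is the Duhamel integral of the two residuals, of $\N(J\eta\otimes J\eta)$, and of $\N(c^\pm\odot z+z\otimes z)$, with appropriate signs. The third force has order $\frac5{12}$. The fourth has order $\frac12$, because $c^\pm,z\in Y_0$ and $|z|\le1$. So $g$ is bounded in $Y_{5/12}$ uniformly in $z$.

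On $(0,T]$, the three remaining terms on the right have $Y_{5/12}$ norm at most $CT^{1/12}\|w\|+CT^{1/6}\|w\|^2$. For small $T$, Picard iteration gives a solution $w$, bounded in $Y_{5/12}$ and non anticipating in $z$. The stated bounds follow. The solution $u^\pm$ takes values in $H$, because the right-hand side of \eqref{e:mild} does.
\end{proof}

\section{Conclusion and remarks}
Theorems \ref{t:critical} and \ref{t:counter} identify $\frac12$ as the exact threshold for the strong Feller property. The continuity points of $P_t$ in $H$ form a $G_\delta$ set containing $H^{1/2}$. They are therefore generic, but for small $t$ they do not fill $H$.

The threshold is the same for all the noises $\sigma_i\approx\lambda_i^{-\gamma/2}$, $\gamma>\frac32$, considered in \cite{Rom}. Indeed, the proof of Theorem \ref{t:counter} uses only that the noise is trace class and that $z$ is continuous in $L^\infty$. For the continuity of $P_t\varphi$ at points of $H^{1/2}$, with $\varphi$ bounded and measurable, repeat the last step of the proof of Theorem \ref{t:critical}. Use the norm of $L^4H^1$ alone, and replace \eqref{e:critlip} by the strong Feller property in $H^1$ from \cite[Theorem 4.1]{Rom}.

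Our counterexample starts from a singular datum, and we prove discontinuity only for small $t$. Uniqueness of the Markov kernel on $D(A)$, and uniqueness in law from smooth data, remain open.

\appendix
\section{Appendix}
We prove Proposition \ref{p:planar}. Consider a planar swirl with angular velocity $\Omega$ and vorticity $Z=2\Omega+r\Omega'$. A perturbation with vorticity $\omega(r)e^{2i\theta}$ has stream function $\psi(r)e^{2i\theta}$, where
\[
\psi(r)=-\frac14\int_0^\infty\min(r/s,s/r)^2\omega(s)s\,ds.
\]
We regard $f=\omega/r^2$ as a radial function on $\R^6$. We work in $\mathcal X=L^1(r^5dr)$, with $\langle f,\varphi\rangle=\int f\varphi\,r^5dr$. The linearised equation becomes
\[
\partial_tf=\Delta_6f+E_\Omega f,\qquad E_\Omega f=-2ir^{-2}(\Omega\omega-Z'\psi/r).
\]
The transpose of $E_\Omega$ is
\begin{equation}\label{e:adj}
E_\Omega^*\varphi(s)=-2i\Bigl[\Omega(s)\varphi(s)+\frac14\int_0^\infty\min(1,r/s)^4\varphi(r)Z'(r)\,dr\Bigr].
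\end{equation}
So $\|E_\Omega\|\le2\|\Omega\|_\infty+\frac12\int|Z'|\,dr$. Moreover $E_\Omega+2i\Omega$ is compact, and its transpose maps $L^\infty$ into $C_0$, the continuous functions vanishing at infinity.

\subsection{The unstable mode of the Taylor vortex}
From now on $\Omega=e^{-r^2/4}$ and $E=E_\Omega$. The instability of this vortex is known numerically \cite{CM}. We prove it by an index count, as in Lin \& Zeng \cite{LZ}.

We use Pontryagin's theorem \cite[Chapter IX]{Bog}. Let a bounded operator on a Hilbert space be symmetric for a Hermitian form given by a bounded invertible operator with exactly one negative direction. Then it has an eigenvector, and it has at most one eigenvalue in the upper half plane, counted with algebraic multiplicity.

\begin{lemma}\label{l:taylor}
The spectrum of $E$ in $\{\mathrm{Re}\,\lambda>0\}$ is a single, algebraically simple eigenvalue $\lambda$. The eigenvectors $f_*$ of $E$ and $\phi$ of $E^*$ are smooth. The first has Gaussian decay and $\phi^{(j)}=O(r^{-4-j})$. Moreover $\langle f_*,1\rangle\ne0$ and $\phi(0)\ne0$.
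\end{lemma}
\begin{proof}
\underline{\emph{Step 1}.} Let $\psi_c=r(\Omega-c)$, $c_0=e^{-2}$ and $y=r^2/4$. Then
\[
Z'=-Q\psi_{c_0},\qquad Q=\frac{y-2}{e^{y-2}-1}>0.
\]
For real $c$ and $\psi$, wherever $\psi_c\ne0$,
\begin{equation}\label{e:picone}
r\Bigl(\psi'^2+\frac{4\psi^2}{r^2}+\frac{Z'\psi^2}{\psi_c}\Bigr)=r\Bigl(\psi'-\frac{\psi\psi_c'}{\psi_c}\Bigr)^2+\frac{3\psi^2}r+\Bigl(\frac{r\psi^2\psi_c'}{\psi_c}\Bigr)'.
\end{equation}
This follows from $\psi_c''+\psi_c'/r-\psi_c/r^2=Z'$. Taking $c=c_0$, we see that the form
\[
q(\psi)=\int\bigl(\psi'^2+4r^{-2}\psi^2-Q\psi^2\bigr)r\,dr
\]
is positive on the hyperplane $\psi(\sqrt8)=0$.

On the other hand, for $\psi=r^2e^{-r^2/8}$ we have
\[
\frac{q(\psi)}{\int\psi^2r\,dr}=\frac34-\frac12\int_0^\infty Q\,y^2e^{-y}dy.
\]
Since $\sinh a/a\le e^{a^2/6}$, we have $Q\ge\exp(-\frac{y-2}2-\frac{(y-2)^2}{24})$. The probability density proportional to $y^2e^{-3y/2}$ has mean $2$ and variance $\frac43$. Jensen's inequality for this density gives
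\[
\frac12\int_0^\infty Q\,y^2e^{-y}dy\ge\frac{8e}{27}e^{-1/18}\ge\frac8{27}\cdot2.7\cdot\frac{17}{18}=\frac{34}{45}>\frac34.
\]
So $q$ has a negative direction.

\noindent\underline{\emph{Step 2}.} On $\mathcal H=L^2(Q^{-1}r\,dr)$, the operator $I_Q\omega=\omega+Q\psi$ is self-adjoint, and differs from the identity by a compact operator. By Step 1 and the Birman-Schwinger principle, it is invertible with exactly one negative direction. The operator
\[
\mathcal L\omega=\Omega\omega-Z'\psi/r=c_0\omega+(\Omega-c_0)I_Q\omega
\]
is symmetric for the form given by $I_Q$. So it has an eigenvalue $c$, and $c\ne c_0$ because $I_Q$ is injective.

Suppose $c$ is real. We may take $\psi$ real, and $\omega=Z'\psi/\psi_c$. If $\Omega(r_c)=c$ with $r_c>0$, then $\omega\in\mathcal H$ forces $\psi(r_c)=0$, and $\psi$ is $C^1$. The left side of \eqref{e:picone} equals $(r\psi\psi')'$. Integrate over each interval on which $\psi_c\ne0$. The boundary terms vanish: at $r_c$ by what we have just said, at $0$ because $\psi=O(r)$ and $\psi'=O(1)$, and at infinity because $\psi,r\psi'=O(r^{-2})$ and $r\psi_c'/\psi_c=O(r^2)$. Hence $\psi=0$, a contradiction.

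As $\mathcal L$ is real, it has exactly one eigenvalue $c$ with $\mathrm{Im}\,c>0$, and this eigenvalue is simple.

\noindent\underline{\emph{Step 3}.} Off the imaginary axis, the spectrum of $E=-2ir^{-2}\mathcal Lr^2$ consists of eigenvalues of finite multiplicity. For a generalised eigenvector, the equation and the formula for $\psi$ show that $\omega$ is bounded with Gaussian decay, so $\omega\in\mathcal H$. Conversely $r^{-2}\mathcal H\subset\mathcal X$. This identifies $\lambda=-2ic$.

By \eqref{e:adj}, $\phi=\psi/(r^2(\Omega-c))$ is an eigenvector of $E^*$. The function $\psi$ is a non-zero solution of $\psi''+\psi'/r-4\psi/r^2=Z'\psi/\psi_c$, whose coefficient is smooth and even with Gaussian decay. Hence $\psi$ is asymptotic to a non-zero multiple of $r^2$ at $0$ and of $r^{-2}$ at infinity. These multiples are $(1-c)\phi(0)$ and $-\frac14\langle f_*,1\rangle$.
\end{proof}

\subsection{One viscous vortex}
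Normalise $\langle f_*,\phi\rangle=1$ and put $\alpha=\mathrm{Re}\,\lambda$. Let $D_\tau f=\tau^{-3}f(\cdot/\sqrt\tau)$, an isometry of $\mathcal X$. The viscous Taylor vortex $\tau^{-2}\Omega(r/\sqrt\tau)$ has the operator $E(\tau)=\tau^{-2}D_\tau ED_\tau^{-1}$. Set
\[
a_\tau(f)=\langle f,\phi(\cdot/\sqrt\tau)\rangle,\qquad b_\tau(f)=\|f-a_\tau(f)D_\tau f_*\|.
\]

\begin{lemma}\label{l:window}
For every $N$ there is $\theta>0$ with the following property. Suppose $\tau_0\le\tau_1\le\theta$, $n:=\tau_0^{-1}-\tau_1^{-1}\le N$ and $\|P(\tau)\|\le\theta\tau^{-2}$. Then the propagator $\mathcal U$ from $\tau_0$ to $\tau_1$ of $\partial_\tau f=(\Delta_6+E(\tau)+P(\tau))f$ satisfies
\[
\|D_{\tau_1}^{-1}\mathcal UD_{\tau_0}-e^{nE}\|\le3.
\]
\end{lemma}
\begin{proof}
In the time $\tau_0^{-1}-\tau^{-1}\in[0,n]$, the function $D_\tau^{-1}f$ evolves with generator $\tau\mathcal G+E+O(\theta)$. Here $\mathcal G=\Delta_6+\frac12r\partial_r+3$ generates a contraction semigroup on $\mathcal X$. The term $O(\theta)$ changes the propagator by at most $C_N\theta$.

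The propagator of $\tau\mathcal G-2i\Omega$ is a contraction. As $\theta\to0$ it converges strongly to that of $-2i\Omega$, and its transpose converges strongly on $C_0$. Expand in the compact operator $E+2i\Omega$, whose transpose takes values in $C_0$. Every term of the Duhamel series that contains this operator converges in norm. The terms of order zero differ by at most $2$.
\end{proof}

On the kernel of $\langle\cdot,\phi\rangle$ we have $\|e^{nE}\|\le Ce^{\alpha n/4}$. So over an interval as in the lemma, with primes denoting final values,
\begin{equation}\label{e:ab}
|a'-e^{\lambda n}a|\le C(|a|+b),\qquad b'\le Ce^{\alpha n/4}(|a|+b),
\end{equation}
where $C$ is independent of $N$. Fix $N$ large, and the corresponding $\theta$. For $n=N$, \eqref{e:ab} gives:
\begin{enumerate}
\item[(C1)] if $b\le|a|$, then $|a'|\ge e^{\alpha N/2}|a|$ and $b'\le\min(1,\frac12|\langle f_*,1\rangle|)\,|a'|$;
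\item[(C2)] if $b>|a|$, then $b'\le e^{\alpha N/3}b$.
\end{enumerate}

Call \emph{ancient} a solution of $\partial_\tau f=(\Delta_6+E(\tau))f$ on $(0,\infty)$ with $\|f\|=O(e^{-\alpha/(2\tau)})$ as $\tau\to0$. An ancient solution satisfies $b\le|a|$ for $\tau\le\theta$. Otherwise, by (C1), $b>|a|$ would hold at all the earlier times obtained by steps of length $N$, and (C2) would contradict the decay. In particular an ancient solution with $a=0$ at one such time vanishes, by (C1). So ancient solutions form a space of dimension at most one.

Let $f^\circ$ be a non-zero ancient solution and $m(\tau)=\langle f^\circ(\tau),1\rangle$. Then $m(0+)=0$, and $m\not\equiv0$ by (C1). Since $\|E(\tau)\|\le C\tau^{-2}$, the solution $f^\circ$ is bounded and $m'=\langle Ef^\circ,1\rangle$ is integrable. The Laplace transform of $m'$ is analytic and not identically zero. We may therefore fix $T>0$ with
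\begin{equation}\label{e:laplace}
\int_0^\infty e^{-(\lambda+2i)t/T}m'(t)\,dt\ne0.
\end{equation}
If no such $f^\circ$ exists, take $T=1$; Step 2 below shows that this case does not occur.

\subsection{Transfer to the next vortex}
\begin{proof}[Proof of Proposition \ref{p:planar}]
In \eqref{e:array} take $\Lambda^2=T/\eps^2$, and let $E_k(t)=E_{\Omega_k(t)}$. Then $E_0(t)=E(t+\eps)$. The vortex $\Omega_1$ has squared width $\hat\tau=t+T/\eps$, and its amplitude tends to $1/T$ as $\eps\to0$, locally uniformly in $t$. Also
\[
\sum_{k<0}\|E_k\|\le\frac C{\Lambda^2t^2},\qquad\sum_{k\ge1}\|E_k\|\le\frac CT,\qquad\sum_{k\ge2}\|E_k\|\le\frac{C\eps^2}{T^2}.
\]
Let $t_2$ be a large constant and $t_1=t_2/\Lambda^2$. Let $f$ solve $\partial_tf=(\Delta_6+\sum_kE_k)f$, with $b_{t_1+\eps}\le|a_{t_1+\eps}|\ne0$ at time $t_1$. We claim that for small $\eps$, at time $t_2$,
\begin{equation}\label{e:claim}
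b_{\hat\tau}\le|a_{\hat\tau}|,\qquad|a_{\hat\tau}|\ge ce^{\alpha/(3\eps)}|a_{t_1+\eps}(f(t_1))|.
\end{equation}
It is enough to prove this along a subsequence of any sequence $\eps\to0$ and of corresponding solutions. The constants $c,C$ below are independent of $t_2$ and $\eps$.

\noindent\underline{\emph{Step 1: growth}.} Fix $\tau_*\le\theta\wedge N^{-1}$ small. For $t\ge t_1$ and $\tau=t+\eps\le\tau_*$,
\[
\tau^2\sum_{k\ne0}\|E_k\|\le C(\Lambda^{-2}+Tt_2^{-2}+\tau_*^2/T)\le\theta,
\]
provided $t_2$ is large and $\eps$ is small. So we can iterate (C1) until $\tau$ enters $[\tau_*/2,\tau_*]$. Normalise $f$ so that $a_\tau=1$ at that time. Then
\begin{equation}\label{e:decay}
\|f(t)\|\le Ce^{-\alpha/(2(t+\eps))},\qquad t_1\le t\le\tau_*,
\end{equation}
and $f$ is bounded on $[t_1,t_2]$ uniformly in $\eps$.

\noindent\underline{\emph{Step 2: the limit at the fine scale}.} By the equation, $\langle f(t),\varphi\rangle$ is locally equicontinuous in $t>0$ for smooth compactly supported $\varphi$. Along a subsequence, $f(t)$ converges against $C_0$ for each $t\in(0,t_2]$. By \eqref{e:adj}, for $\varphi\in C_0$ we have $E_0^*(t)\varphi\to E^*(t)\varphi\in C_0$ and $E_1^*\varphi\to-2i\varphi/T$, both uniformly. The other vortices disappear in the limit.

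Hence the limit is $e^{-2it/T}$ times a solution of the one vortex equation, with values in $\mathcal X$ by heat smoothing. By \eqref{e:decay} this solution is ancient. As $\phi\in C_0$, the normalisation passes to the limit. So the limit is $\gamma e^{-2it/T}f^\circ(t)$, with $|\gamma|\ge c$.

\noindent\underline{\emph{Step 3: the unstable component at the coarse scale}.} Let $\hat a(t)=a_{\hat\tau}(f(t))$. The time derivative and the Laplacian of $\phi(\cdot/\sqrt{\hat\tau})$ are $O(\eps)$. So
\[
\frac{d\hat a}{dt}=\frac\lambda T\hat a+\bigl\langle f,E_0^*\phi(\cdot/\sqrt{\hat\tau})\bigr\rangle+o(1),
\]
where the error tends to $0$ in $L^1(t_1,t_2)$; for the finer vortices this uses \eqref{e:decay}. Moreover $\hat a(t_1)\to0$, and $E_0^*\phi(\cdot/\sqrt{\hat\tau})\to\phi(0)E^*(t)1\in C_0$ uniformly. By Step 2 and dominated convergence,
\[
e^{-\lambda t_2/T}\hat a(t_2)\longrightarrow\gamma\,\phi(0)\int_0^{t_2}e^{-(\lambda+2i)t/T}m'(t)\,dt.
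\]
By \eqref{e:laplace}, $|\hat a(t_2)|\ge ce^{\alpha t_2/T}$ if $t_2$ is large and $\eps$ is small.

\noindent\underline{\emph{Step 4: the remaining component}.} Rescale by $\Lambda$ and apply Lemma \ref{l:window}, with $t_2/T+1$ in place of $N$. For small $\eps$ and $s\le t\le t_2$, the propagator $\mathcal U_1$ of $\Delta_6+E_1$ satisfies
\[
\|\mathcal U_1(t,s)\|\le Ce^{\alpha(t-s)/T},\qquad b_{\hat\tau}(\mathcal U_1(t,s)g)\le Ce^{\alpha(t-s)/(4T)}\|g\|.
\]
On $[\tau_*,t_2]$ we have $\sum_{k\ne1}\|E_k\|\le Ct^{-2}$ for small $\eps$. Gronwall's lemma gives $\|f(t)\|\le Ce^{\alpha t/T}$, and Duhamel's formula then gives
\[
b_{\hat\tau}(f(t_2))\le Ce^{\frac{\alpha t_2}{4T}}+C\int_{\tau_*}^{t_2}e^{\frac{\alpha(t_2-t)}{4T}}t^{-2}e^{\frac{\alpha t}T}dt\le Ct_2^{-2}e^{\alpha t_2/T}.
\]
For $t_2$ large, Step 3 gives the first inequality in \eqref{e:claim}. The second follows from Step 3 and from \eqref{e:decay} at $t=t_1$.

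\noindent\underline{\emph{Step 5: iteration}.} At time $t_2$ we have $\hat\tau=\Lambda^2(t_1+\eps)$, so by self-similarity \eqref{e:claim} can be iterated. Start from $f(t_1)=D_{t_1+\eps}f_*$, whose velocity field $w$ lies in $L^2(\R^2)$. At time $\Lambda^{2n}t_1$, with $\tau=\Lambda^{2n}(t_1+\eps)$, we get $|a_\tau|\ge(ce^{\alpha/(3\eps)})^n$. An integration by parts and the decay of $\phi$ give $|a_\tau(f)|\le C\tau\|w\|_{L^2}$. Therefore
\[
\Lambda^{2\mu}\ge c\,e^{\alpha/(3\eps)}\Lambda^{-2}.
\]
Since $\Lambda^2=T/\eps^2$, this gives $\mu>1$ for small $\eps$.
\end{proof}

\end{document}
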